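# Sequential Posted Prices Give a √2-Approximation in Every Matroid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yan (2010) proved that in every matroid environment, a sequential posted-price mechanism with predetermined prices and order is an $e/(e-1)\approx1.582$ approximation to the optimal revenue or welfare. We improve the factor to $\sqrt2\approx1.414$ for the same class of mechanisms. For identically distributed values we determine the optimal factor over all matroids: it is the Hill–Kertz constant $1.341\ldots$. For $p$-independent systems we improve Yan's factor $p+1$ to $p/(1-e^{-p})$.

## 1. Introduction

A seller faces a finite set $N$ of agents with independent values drawn from known distributions. She may serve any set in a downward-closed family $\mathcal I\subseteq2^N$.

A *sequential posted-price mechanism* (SPM) fixes in advance an order of the agents and a price for each. It offers each agent her price in turn, provided that serving her is still feasible. The objective is expected revenue or expected welfare. We write OPT for the optimal value, which is attained by Myerson's mechanism [14] or by VCG, respectively.

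### Previous results

Building on Chawla, Hartline, Malec and Sivan [4], Yan [16] showed that SPMs obtain the following fractions of OPT:

- $1-1/e$ for matroids;
- $1-k^k/(e^kk!)$ for $k$-unit auctions;
- $1/(p+1)$ for $p$-independent systems.

Better bounds are known for special matroids. Beyhaghi et al. [2] improved the $k$-unit bound. Husić et al. [11] refined the correlation gap in terms of rank and girth. For a single item, Peng and Tang [15] recently obtained $0.745$.

Even for a single item and i.i.d. values, no guarantee can exceed the constant $\gamma_*=0.7454\ldots$ defined by

$$\int_0^1\frac{dh}{1/\gamma_*-1+h(1-\ln h)}=1. \tag{1}$$

This is due to Hill and Kertz [10, 12] for welfare, and it transfers to revenue by [6]. Correa et al. [5] attained $\gamma_*$ for a single item and i.i.d. values.

For general matroids, $1-1/e$ has to my knowledge remained the best bound for SPMs. If prices may adapt to earlier sales, the best bounds I know follow from the recent prophet inequalities of Esfandiari and Hajiaghayi [9]. They obtain $1-1/e+1.14\cdot10^{-6}$ in general and $0.6767$ for i.i.d. values. Also with adaptive prices, MacRury, Nuti and Vondrák [13] obtain $(1-e^{-p})/p$ for $p$-matchoids, a subclass of $p$-independent systems.

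### New results

Each theorem holds for revenue and for welfare, with deterministic prices and order fixed in advance.

**Theorem 1.** In every matroid environment, some SPM has value at least $\mathrm{OPT}/\sqrt2$.

**Theorem 2.** In every matroid environment with i.i.d. values, some SPM has value at least $\gamma_*\,\mathrm{OPT}$. This constant is best possible.

**Theorem 3.** In every $p$-independent environment, some SPM has value at least $\frac{1-e^{-p}}{p}\,\mathrm{OPT}$.

| Environment | Yan | Best since, with adaptive prices | This paper, with fixed prices |
|---|---|---|---|
| Matroid | $1-1/e\approx0.6321$ | $1-1/e+1.14\cdot10^{-6}$ | $0.7071$ |
| Matroid, i.i.d. | $0.6321$ | $0.6767$ | $0.7454$ (optimal) |
| $p$-independent | $1/(p+1)$ | $(1-e^{-p})/p$, matchoids only | $(1-e^{-p})/p$ |

As in Yan's theorem, the seller chooses the order. The results of [9, 13] also hold under random arrival, about which we make no claim. We do not improve the known bounds for $k$-unit auctions.

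### The idea

The correlation-gap argument bounds OPT by a relaxation that can exceed it by a factor approaching $e/(e-1)$. To do better, we compare directly with the random threshold that the optimal mechanism presents to each agent.

We use two lower bounds on the expected rank of a random set, each a sum of one term per agent. They reduce the matroid problem to a single-agent problem. Solving that problem gives two randomized SPMs with

$$\mathrm{OPT}\le \mathrm{ALG}_{\rm I}+(\sqrt2-1)\,\mathrm{ALG}_{\rm II}.$$

Taking the better of two pricing rules is also the strategy of [2], although the rules here are different.

## 2. Reduction to single agents

### Quantiles

As in [16], each value has a positive smooth density on a bounded interval $[0,\bar v]$. Write agent $i$'s value as $v_i(U_i)$, where $v_i$ is decreasing and the $U_i$ are independent and uniform on $[0,1]$.

The price $v_i(q)$ is accepted with probability $q$. Its expected gain is $\rho_i(q)=qv_i(q)$ for revenue and $\rho_i(q)=\int_0^qv_i$ for welfare. Let $R_i$ be the least concave majorant of $\rho_i$. It is continuous and satisfies $0\le R_i(q)\le\bar vq$.

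For each $q$, some mixture of two prices is accepted with probability $q$ and has expected gain $R_i(q)$. We call this *offering quantile $q$*. Its *effective price* is

$$P_i(q)=R_i(q)/q,\qquad P_i(0)=\lim_{q\downarrow0}P_i(q).$$

By concavity, $P_i$ is nonincreasing. An agent is *willing* if her value is at least the price drawn for her.

All our mechanisms are distributions over deterministic SPMs, with randomness independent of the values. So some deterministic SPM does at least as well as each of them.

### Threshold rules

A *threshold rule* is a family of random variables $Q_i\in[0,1]$ such that $Q_i$ depends only on $(U_j)_{j\ne i}$ and

$$W=\{i:U_i<Q_i\}\in\mathcal I\quad\text{almost surely.}$$

Put $z_i=\mathbb EQ_i=\Pr[i\in W]$.

With fixed tie-breaking, Myerson's mechanism and VCG allocate by threshold rules, and their value is $\sum_i\mathbb E\rho_i(Q_i)$. For the optimal mechanism's rule we therefore have

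$$\mathrm{OPT}\le\sum_i\mathbb E\,R_i(Q_i). \tag{2}$$

### Lotteries and demand curves

In Sections 2–4, $\mathcal I$ is a matroid with rank function $r$ and closure operator $\mathrm{cl}$. For $y\in[0,1]^N$, let $F(y)$ be the expected rank of a set that contains each $i$ independently with probability $y_i$.

A *lottery* for agent $i$ is a random quantile $\tilde q_i$. Its *demand curve* is

$$y_i(\theta)=\mathbb E\big[\tilde q_i\,\mathbf 1\{P_i(\tilde q_i)>\theta\}\big],\qquad\theta\ge0.$$

Given a lottery for each agent, draw the $\tilde q_i$ independently and offer them in decreasing order of effective price.

**Lemma 4.** This randomized SPM has value $\int_0^\infty F(y(\theta))\,d\theta$.

*Proof.* Condition on all the $\tilde q_i$. Whether $i$ receives an offer is independent of her value and of her two-price mixture. So her expected contribution is $P_i(\tilde q_i)\Pr[i\text{ is served}]$. The value of the SPM is thus the integral over $\theta$ of the expected number of served agents with effective price above $\theta$.

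These served agents form a basis of the set of willing agents with effective price above $\theta$. Without the conditioning, that set contains each $i$ independently with probability $y_i(\theta)$. ∎

**Lemma 5.** For every threshold rule and every $y\in[0,1]^N$,

$$\text{(a)}\quad F(y)\ge\sum_{i:z_i>0}z_i\big(1-e^{-y_i/z_i}\big),\qquad\qquad\text{(b)}\quad F(y)\ge\sum_i\mathbb E\min(Q_i,y_i).$$

*Proof.* For (b), the set $\{i:U_i<y_i\}$ has expected rank $F(y)$. Its intersection with $W$ is independent in the matroid and contains $i$ with probability $\mathbb E\min(Q_i,y_i)$.

For (a), define $G(x)=F\big((1-e^{-x_i})_i\big)$ for $x\ge0$. Dughmi, Roughgarden and Yan [8] proved that $G$ is concave, and we recall the argument.

We have $G(x)=\mathbb E\,r(S)$, where $S$ is the support of independent Poisson counts with means $x_i$. Hence for all $i,j$, including $i=j$,

$$\partial_i\partial_jG=\mathbb E\big[r(S+i+j)-r(S+i)-r(S+j)+r(S)\big].$$

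The bracket is $-1$ if $i,j\notin\mathrm{cl}(S)$ and $\mathrm{cl}(S+i)=\mathrm{cl}(S+j)$, and it is $0$ otherwise. For each $S$, the matrix of brackets is therefore the negative of a sum of all-ones diagonal blocks. It is negative semidefinite, so $G$ is concave.

Now let $X_i=(y_i/z_i)\mathbf 1\{i\in W\}$, with $X_i=0$ if $z_i=0$. Then $\mathbb EX\le y$. By monotonicity and Jensen's inequality,

$$F(y)\ge G(y)\ge\mathbb E\,G(X).$$

Since $W\in\mathcal I$, we have $G(X)=\sum_{i\in W}(1-e^{-y_i/z_i})$ almost surely. Taking expectations gives (a). ∎

## 3. General matroids

Put $b=\sqrt2-1$, and note that $be>1$.

**Proposition 6.** Let $R:[0,1]\to[0,\infty)$ be continuous and concave, with $R(q)\le\bar vq$, and let $z>0$. There are numbers $\beta,C$ and two lotteries, with demand curves $y^{\rm I}$ and $y^{\rm II}$, such that

$$\int_0^\infty z\big(1-e^{-y^{\rm I}(\theta)/z}\big)\,d\theta=\beta+Cz \tag{3}$$

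and

$$R(q)\le\beta+Cq+b\int_0^\infty\min\big(q,y^{\rm II}(\theta)\big)\,d\theta\qquad\text{for all }q\in[0,1]. \tag{4}$$

*Proof of Theorem 1.* Use the threshold rule of the optimal mechanism. Agents with $z_i=0$ contribute nothing to (2), and we offer them quantile $0$.

For every other agent, apply Proposition 6 to $(R_i,z_i)$. Substitute $q=Q_i$ in (4), take expectations, and use (3). This gives

$$\mathbb ER_i(Q_i)\le\int_0^\infty z_i\big(1-e^{-y_i^{\rm I}(\theta)/z_i}\big)d\theta+b\int_0^\infty\mathbb E\min\big(Q_i,y_i^{\rm II}(\theta)\big)d\theta .$$

Let $\mathrm{ALG}_{\rm I}$ be the value of the SPM that uses every agent's first lottery, and define $\mathrm{ALG}_{\rm II}$ likewise. Summing over $i$ and applying Lemmas 4 and 5 gives $\mathrm{OPT}\le\mathrm{ALG}_{\rm I}+b\,\mathrm{ALG}_{\rm II}$. So one of the two SPMs has value at least $\mathrm{OPT}/(1+b)=\mathrm{OPT}/\sqrt2$. ∎

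The rest of this section proves Proposition 6. The case $R\equiv0$ is trivial. Otherwise, write $P(q)=R(q)/q$, so that $P(0)>0$.

### 3.1 The first lottery

For $w\ge0$ let

$$u(w)=\max_{0\le q\le1}\big(R(q)-wq\big),$$

and let $q(w)$ be the largest maximizer. The function $u$ is convex and 1-Lipschitz, $q(w)$ is nonincreasing, and $u'(w)=-q(w)$ almost everywhere.

On $[0,P(0))$ both $u$ and $q$ are positive, and $u(w)\le P(0)-w$. Hence $\int_0^{P(0)}dw/u(w)=\infty$. So there is a unique $A\in(0,P(0))$ with

$$\int_0^A\frac{dw}{u(w)}=\frac1z .$$

Define

$$\beta=u(A),\qquad C=A-\frac\beta z=\int_0^A\Big(1-\frac{\beta}{u(w)}\Big)dw\in(0,A).$$

**Lottery I.** Draw $w\in[0,A]$ with density $z/u(w)$, and offer quantile $q(w)$.

The effective price $P(q(w))$ is nondecreasing in $w$. So it exceeds $\theta$ on an interval with endpoints $w_\theta$ and $A$, where $w_\theta=A$ if the interval is empty. Therefore

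$$y^{\rm I}(\theta)=\int_{w_\theta}^A\frac{zq(w)}{u(w)}dw=z\ln\frac{u(w_\theta)}\beta,$$

and

$$z\big(1-e^{-y^{\rm I}(\theta)/z}\big)=z\Big(1-\frac\beta{u(w_\theta)}\Big)=z\beta\int_{w_\theta}^A\frac{q(w)}{u(w)^2}dw .$$

Integrate over $\theta$, and use $R(q(w))=u(w)-wu'(w)$, which holds almost everywhere. The result is

$$z\beta\int_0^A\frac{R(q(w))}{u(w)^2}dw=z\beta\int_0^A\Big(\frac w{u(w)}\Big)'dw=zA=\beta+Cz .$$

This proves (3).

### 3.2 A finite sequence of prices

Multiplying $R$ by a constant multiplies $A$, $\beta$, $C$ and all effective prices by that constant. So we may assume $\beta=1$.

For $0<s\le1$, let $\lambda(s)$ be the length of the interval $\{w\ge0:u(w)\ge1/s\}$. Then

$$C=\int_0^1\lambda(s)\,ds,\qquad\qquad\lambda(s)\ge P(q)-\frac1{sq}\quad\text{for all }0<q\le1. \tag{5}$$

The identity is Fubini's theorem. The inequality follows from $u(w)\ge q\,(P(q)-w)$.

Set $\pi_0=0$. For $j=1,2,\dots$, put $w_j=C+b\pi_{j-1}$. As long as $w_j<A$, define

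$$q_j=q(w_j),\qquad\pi_j=P(q_j),\qquad\epsilon_j=u(w_j)-1>0 .$$

The first step is defined because $w_1=C<A$.

We claim that the $\pi_j$ grow geometrically. Let $x=R(q_j)=\pi_jq_j$, so that $x\ge u(w_j)>1$. Integrating (5) over $s\in[1/x,1]$ gives $q_jC\ge x-1-\ln x$. Since $\ln x\le x/e$,

$$0<\epsilon_j=x-q_jC-bq_j\pi_{j-1}-1\le\ln x-bq_j\pi_{j-1}\le q_j\big(\pi_j/e-b\pi_{j-1}\big).$$

Thus $\pi_j>be\,\pi_{j-1}$, as claimed.

Consequently there is a first $m\ge1$ with $w_{m+1}\ge A$. Set $\epsilon_{m+1}=0$. The $\pi_j$ strictly increase, and the $q_j$ and $\epsilon_j$ strictly decrease.

With the convention $1/q_0=0$, define for $1\le j\le m$ the positive numbers

$$\delta_j=\pi_j-\pi_{j-1},\qquad a_j=\frac{1/q_j-1/q_{j-1}}{\delta_j}.$$

**Lemma 7.** $\displaystyle\sum_{j=1}^m a_j(\epsilon_j-\epsilon_{j+1})\le b$.

We prove the lemma in Section 3.4, after showing how it completes the construction.

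### 3.3 The second lottery

Let

$$Y_j=\frac{\epsilon_j-\epsilon_{j+1}}{b\,\delta_j}\quad(1\le j\le m),\qquad Y_{m+1}=0 .$$

The number $-Y_j$ is the slope of the chord of the convex function $(u-1)^+$ over $[w_j,w_{j+1}]$. Hence $Y_1\ge\dots\ge Y_m>0$.

**Lottery II.** Offer quantile $q_j$ with probability $(Y_j-Y_{j+1})/q_j$, for $1\le j\le m$. With the remaining probability, offer quantile $0$.

This is a valid lottery. Indeed, summation by parts and Lemma 7 give

$$\sum_j\frac{Y_j-Y_{j+1}}{q_j}=\sum_jY_ja_j\delta_j=\frac1b\sum_ja_j(\epsilon_j-\epsilon_{j+1})\le1 .$$

The demand curve $y^{\rm II}$ equals $Y_j$ on $[\pi_{j-1},\pi_j)$ and vanishes from $\pi_m$ on. So $t\mapsto b\int_t^\infty y^{\rm II}$ is the piecewise linear interpolant, at $\pi_0,\dots,\pi_m$, of the convex function $t\mapsto(u(C+bt)-1)^+$. Both functions vanish for $t\ge\pi_m$. It follows that

$$b\int_t^\infty y^{\rm II}(\theta)\,d\theta\ge u(C+bt)-1\qquad\text{for all }t\ge0 .$$

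Given $q\in[0,1]$, choose $t\ge0$ such that $y^{\rm II}\ge q$ on $[0,t)$ and $y^{\rm II}\le q$ on $[t,\infty)$. By the definition of $u$,

$$b\int_0^\infty\min(q,y^{\rm II})\,d\theta\ \ge\ btq+u(C+bt)-1\ \ge\ R(q)-Cq-1 .$$

This proves (4).

### 3.4 Proof of Lemma 7

**Step 1: a system of inequalities.** For $0\le k\le m$ and $1\le j\le m$, the definition of $u$ gives

$$\pi_k-w_j\le\frac{1+\epsilon_j}{q_k},\qquad\text{with equality for }k=j. \tag{6}$$

Comparing $k=j$ with $k=j-1$ gives $a_j\le1/(1+\epsilon_j)$. For $j<m$, comparing $k=j$ with $k=j+1$ gives $a_{j+1}\ge1/(1+\epsilon_j)$. Thus $0<a_1\le\dots\le a_m<1$.

By (5) and this monotonicity,

$$\lambda(s)\ge\max_{0\le k\le m}\sum_{i\le k}\delta_i\Big(1-\frac{a_i}s\Big)=\sum_i\delta_i\Big(1-\frac{a_i}s\Big)^+ .$$

Integrating over $s$ gives

$$C\ge\sum_i\delta_i\,\ell(a_i),\qquad\text{where }\ell(a)=1-a+a\ln a .$$

The equality in (6) reads $\sum_{i\le j}\delta_i-C-b\pi_{j-1}=(1+\epsilon_j)\sum_{i\le j}\delta_ia_i$. Substitute the bound on $C$ and write $L_i=\ln(1/a_i)>0$. For $1\le j\le m$ we obtain

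$$b\sum_{i<j}\delta_i+\sum_{i>j}\delta_i\,\ell(a_i)\ \le\ \sum_{i\le j}\delta_i\,a_i\,(L_i-\epsilon_j). \tag{7}$$

From now on we use only (7), the bounds $0<a_j<1$, and the monotonicity of the $\epsilon_j$. Since (7) is homogeneous in the $\delta_i$, we may assume $\delta_1=1$.

We also need two elementary facts. For $a=e^{-L}$ with $L>0$, and any $\epsilon\ge0$,

$$a(L-\epsilon)\le e^{-1-\epsilon},\qquad\qquad\ell(a)=a(e^L-1-L)\ge\frac{aL^2}2\ge2\epsilon\,a(L-\epsilon). \tag{8}$$

**Step 2: the first three inequalities.** If $m=1$, then (7) gives $a_1\epsilon_1\le a_1L_1\le1/e<b$, and we are done.

So let $m\ge2$, and abbreviate

$$a=a_2,\quad L=L_2,\quad\delta=\delta_2,\quad\epsilon=\epsilon_2,\quad\zeta=\epsilon_3\in[0,\epsilon],$$

$$\Delta=\sum_{i\ge3}\delta_i\,\ell(a_i),\qquad\sigma=b-e^{-1-\epsilon}+\Delta>0 .$$

Inequality (7) for $j=1$, together with (8), gives

$$a_1(\epsilon_1-\epsilon)\le e^{-1-\epsilon}-\delta\ell(a)-\Delta=b-\sigma-\delta\ell(a).$$

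The other terms of the sum in Lemma 7 total at most $a(\epsilon-\zeta)+\zeta$. So it suffices to prove

$$\sigma+\delta\ell(a)\ge a\epsilon+(1-a)\zeta. \tag{9}$$

Inequality (7) for $j=2$, together with (8), gives

$$\delta a(L-\epsilon)\ge\sigma\qquad\text{and}\qquad1+\delta\ge be^{1+\epsilon}\ge be^{1+\zeta}.$$

In particular $t:=L-\epsilon$ is positive, and (8) yields

$$\delta\ell(a)\ge\sigma\,\frac{L^2}{2t}. \tag{10}$$

If $m\ge3$, inequality (7) for $j=3$ gives

$$\delta_3a_3(L_3-\zeta)\ge(1+\delta)(b-e^{-1-\zeta})\ge b\,(be^{1+\zeta}-1).$$

Apply (8) again, and note that $2b(be-1)>0.1$ and $2b^2e>0.9$. We get

$$\Delta\ge2b\zeta\,(be^{1+\zeta}-1)\ge0.1\,\zeta+0.9\,\zeta^2\ge0.2\,\zeta-\tfrac1{360}.$$

This also holds for $m=2$, where $\zeta=0$. Since $b-\frac1{360}>0.411$,

$$\sigma\ge0.411-e^{-1-\epsilon}+0.2\,\zeta. \tag{11}$$

**Step 3: two quadratic estimates.** By (10) and (11), inequality (9) follows once we show

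$$\big(0.411-e^{-1-\epsilon}+0.2\,\zeta\big)\Big(1+\frac{L^2}{2t}\Big)\ge e^{-L}\epsilon+(1-e^{-L})\zeta \tag{12}$$

whenever $t>0$, $0\le\zeta\le\epsilon$ and $L=t+\epsilon$. Both sides are affine in $\zeta$, so it is enough to check the two endpoints. We use $1/e<0.368$ and $e^\epsilon\ge1+\epsilon+\epsilon^2/2$.

*The case $\zeta=0$.* After multiplying by $e^L$, the claim is

$$(0.411\,e^\epsilon-1/e)\cdot e^t\Big(1+\frac{L^2}{2t}\Big)\ge\epsilon .$$

The first factor is at least $0.043+0.411\epsilon+0.2\epsilon^2$. The second is at least

$$1+t+\frac{(t+\epsilon)^2}{2t}=1+\epsilon+\frac{3t}2+\frac{\epsilon^2}{2t}\ge1+(1+\sqrt3)\,\epsilon\ge1+2.73\,\epsilon .$$

So the product minus $\epsilon$ is at least $0.043-0.472\epsilon+1.32\epsilon^2$. This is positive, because $0.472^2<0.223$ and $4\cdot0.043\cdot1.32>0.227$.

*The case $\zeta=\epsilon$.* The right side of (12) is $\epsilon$, and $L^2/(2t)\ge2\epsilon$. So it suffices to show $(0.411+0.2\epsilon-e^{-1-\epsilon})(1+2\epsilon)\ge\epsilon$. This is equivalent to

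$$(0.411+0.022\,\epsilon+0.4\,\epsilon^2)\,e^\epsilon-(1+2\epsilon)/e\ge0 .$$

The left side is at least $0.043-0.303\epsilon+0.62\epsilon^2$. This is positive, because $0.303^2<0.092$ and $4\cdot0.043\cdot0.62>0.106$.

This proves Lemma 7, and with it Proposition 6 and Theorem 1. ∎

## 4. Identically distributed values

We now prove Theorem 2. Optimality follows from the single-item upper bound quoted with (1), so only the guarantee needs proof. All agents have the same curves $R$ and $P$, although the matroid need not be symmetric. Write $\gamma=\gamma_*$.

### 4.1 The thresholds

For any threshold rule, $\sum_i\mathbb ER(Q_i)=\mathbb E\sum_{i\in W}R'(U_i)$. Let $\bar q$ maximize $R$. Since $R'$ is nonincreasing, the sum $\sum_{i\in W}R'(U_i)$ is maximized over $W\in\mathcal I$ by running greedy in increasing order of $U_i$ and stopping at $\bar q$.

This greedy algorithm is itself a threshold rule, with

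$$Q_i=\min\Big(\bar q,\ \inf\big\{q\ge0:\ i\in\mathrm{cl}\{j\ne i:U_j\le q\}\big\}\Big).$$

So (2) holds for these thresholds, and we use them from now on.

Fix an agent $i$, and write $Q=Q_i$ and $H(q)=\Pr[Q>q]$. The next lemma is a form of the "increasing failure rate average" property of monotone systems [3]. The same property is used in [9].

**Lemma 8.** $H(cq)\ge H(q)^c$ for all $q\ge0$ and $0<c\le1$.

*Proof.* For $q\ge\bar q$ the right side is zero. For $q<\bar q$, $H(q)$ is the probability that a random set with independent inclusion probability $q$ does not span $i$. The sets that do not span $i$ form a downward-closed family. We prove the inequality for every downward-closed family, by induction on the ground set. It is trivial when the ground set is empty.

Let $h_0\ge h_1$ be the probabilities of the family at rate $q$, conditional on the last element being absent or present, respectively. We may assume $h_0>0$, and we put $x=h_1/h_0\in[0,1]$. By induction and Bernoulli's inequality, the probability at rate $cq$ is at least

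$$h_0^c\,(1-cq+cq\,x^c)\ge h_0^c\,\big(1-cq(1-x)\big)\ge h_0^c\,\big(1-q(1-x)\big)^c=\big((1-q)h_0+qh_1\big)^c.\qquad∎$$

For $t>0$ define $\phi(t)=\sup\{q\ge0:H(q)>e^{-t}\}$, with $\sup\emptyset=0$. Then $\phi$ is nondecreasing, and $Q$ has the law of $\phi(Z)$ for a standard exponential variable $Z$. Lemma 8 gives $\phi(ct)\ge c\,\phi(t)$ for $0<c\le1$. In other words,

$$\phi(t)/t\ \text{ is nonincreasing.} \tag{13}$$

### 4.2 The lottery

Define

$$\mu(s)=\int_0^ste^{-t}dt=1-(1+s)e^{-s},\qquad f(s)=\frac{\gamma e^{-s}}{1-\gamma\mu(s)} .$$

Substituting $h=e^{-s}$ in (1) shows that $f$ is a probability density on $(0,\infty)$. It corresponds to the limiting single-item schedule of [5].

The agent's lottery draws $s$ with density $f$ and offers quantile $\phi(s)$. To analyze it, put

$$\psi(y)=\mathbb E\min(Q,y),\qquad Y(s)=\int_0^s\phi(t)f(t)\,dt,\qquad M(s)=\gamma\int_0^s\phi(t)e^{-t}dt .$$

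**Lemma 9.** $\psi(Y(s))\ge M(s)$ for all $s\in[0,\infty]$.

*Proof.* For $0<s<\infty$, define $k=k(s)$ by $1-e^{-k}=\gamma\mu(s)$. Then $0<k\le s$. Let $c=\phi(k)/k$. By (13), $\phi(t)\ge ct$ for $t\le k$, and $\phi(t)\le ct$ for $t\ge k$. Therefore

$$\begin{aligned}\psi(\phi(k))-M(s)&=(1-\gamma)\int_0^k\phi(t)e^{-t}dt+\phi(k)e^{-k}-\gamma\int_k^s\phi(t)e^{-t}dt\\&\ge c\,\big[\mu(k)+ke^{-k}-\gamma\mu(s)\big]=0 .\end{aligned}$$

The function $D(s)=\psi(Y(s))-M(s)$ is Lipschitz, and $D(0)=0$. If $D(s)<0$, the last display forces $Y(s)<\phi(k)$. On $[0,\phi(k)]$ the slope of $\psi$ is at least $\Pr[Q\ge\phi(k)]\ge e^{-k}$. Hence, for almost every $s$ with $D(s)<0$,

$$D'(s)\ge e^{-k}\phi(s)f(s)-\gamma\phi(s)e^{-s}=0 .$$

So $D$ never becomes negative. The case $s=\infty$ follows by continuity. ∎

*Proof of Theorem 2.* Fix $\theta\ge0$. Since $P\circ\phi$ is nonincreasing, $\{t:P(\phi(t))>\theta\}$ is an initial interval. Let $s\in[0,\infty]$ be its right endpoint. The agent's demand is $y(\theta)=Y(s)$, so Lemma 9 gives

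$$\mathbb E\min(Q,y(\theta))\ge M(s)=\gamma\,\mathbb E\big[Q\,\mathbf 1\{P(Q)>\theta\}\big].$$

The integral of the right side over $\theta$ is $\gamma\,\mathbb ER(Q)$. Sum over the agents. By Lemma 4, Lemma 5(b) and (2), the SPM has value at least $\gamma\,\mathrm{OPT}$. ∎

## 5. $p$-independent systems

A downward-closed system is *$p$-independent* if, for every $T\subseteq N$, the sizes of any two maximal feasible subsets of $T$ differ by a factor of at most $p$.

We keep Yan's prices and perturb his order at random. The perturbation follows Aggarwal et al. [1], and the gain-splitting analysis follows Devanur, Jain and Kleinberg [7]. The function $g$ below solves the same differential equation as the discount function in [13].

*Proof of Theorem 3.* Let $z_i$ be the winning probabilities in the optimal mechanism, and put $c_i=P_i(z_i)$. By (2) and concavity, $\mathrm{OPT}\le\sum_iz_ic_i$. Discard the agents with $z_ic_i=0$.

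Let

$$g(t)=\frac{1-e^{-p(1-t)}}p,\qquad\text{so that}\quad g(1)=0\quad\text{and}\quad1-pg=-g'>0 .$$

Draw independent uniform $t_i\in[0,1]$, and give agent $i$ the priority $\xi_i=c_ig(t_i)$. Offer each agent $i$ quantile $z_i$, in decreasing order of priority. Let $S$ be the served set. As in Lemma 4, the value of this SPM is $\mathbb E\sum_{i\in S}c_i$.

Let $S_\theta$ be the set of served agents with priority above $\theta$. Let $S^{-i}_\theta$ be the corresponding set when agent $i$ is removed from the run. Define

$$\tau_i=\sup\{\theta\ge0:S_\theta^{-i}+i\notin\mathcal I\},\qquad\sup\emptyset=0 .$$

Then $\tau_i$ depends only on the other agents. Almost surely, $i$ receives an offer whenever $\xi_i>\tau_i$. Since $c_i-p\xi_i=-c_ig'(t_i)\ge0$,

$$\mathbb E\big[(c_i-p\xi_i)\mathbf 1\{i\in S\}\mid\tau_i\big]\ge z_i\int_0^1-c_ig'(t)\,\mathbf 1\{c_ig(t)>\tau_i\}\,dt\ge z_i\big(c_ig(0)-\tau_i\big). \tag{14}$$

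Now fix an outcome and a level $\theta\ge0$. If $i\notin S_\theta$, then $S_\theta=S_\theta^{-i}$. If also $\tau_i>\theta$, then $S_\theta+i\notin\mathcal I$ by downward closure. So $S_\theta$ is a maximal feasible subset of $S_\theta\cup\{i:\tau_i>\theta\}$.

By $p$-independence, every feasible set therefore contains at most $p|S_\theta|$ agents with $\tau_i>\theta$. The vector $z$ is an average of indicator vectors of feasible sets, so $\sum_iz_i\mathbf 1\{\tau_i>\theta\}\le p|S_\theta|$. Integrating over $\theta$ gives

$$\sum_iz_i\tau_i\le p\sum_{i\in S}\xi_i. \tag{15}$$

Take expectations in (14), sum over $i$, and apply (15). We obtain

$$\mathbb E\sum_{i\in S}c_i\ge g(0)\sum_iz_ic_i\ge\frac{1-e^{-p}}p\,\mathrm{OPT}.\qquad∎$$

## 6. Concluding remarks

**Information used.** Each agent's lotteries in Theorem 1 depend only on her own distribution and her winning probability $z_i$, as in Yan's mechanism. Running SPM I with probability $1/\sqrt2$, and SPM II otherwise, attains the guarantee without comparing their values.

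**Prophet inequalities.** The proofs use only the properties of $R_i$ listed in Section 2. Taking $R_i(q)=\int_0^qv_i$ and breaking ties at atoms at random, they apply to arbitrary bounded, nonnegative, independent weights. They give order-selection matroid prophet inequalities with non-adaptive thresholds. The ratio is $1/\sqrt2$ in general and $\gamma_*$ for i.i.d. weights.

**What remains open.** We do not claim that $\sqrt2$ is optimal. The best factor for general matroids now lies between $1.341$ and $1.415$.

## References

1. G. Aggarwal, G. Goel, C. Karande, A. Mehta. Online vertex-weighted bipartite matching and single-bid budgeted allocations. SODA 2011.
2. H. Beyhaghi, N. Golrezaei, R. Paes Leme, M. Pál, B. Sivan. Improved revenue bounds for posted-price and second-price mechanisms. *Operations Research*, 2021. arXiv:1807.03435.
3. Z. W. Birnbaum, J. D. Esary, A. W. Marshall. A stochastic characterization of wear-out for components and systems. *Annals of Mathematical Statistics*, 1966.
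4. S. Chawla, J. Hartline, D. Malec, B. Sivan. Multi-parameter mechanism design and sequential posted pricing. STOC 2010.
5. J. Correa, P. Foncea, R. Hoeksma, T. Oosterwijk, T. Vredeveld. Posted price mechanisms and optimal threshold strategies for random arrivals. *Mathematics of Operations Research*, 2021.
6. J. Correa, P. Foncea, D. Pizarro, V. Verdugo. From pricing to prophets, and back! *Operations Research Letters*, 2019.
7. N. Devanur, K. Jain, R. Kleinberg. Randomized primal-dual analysis of RANKING for online bipartite matching. SODA 2013.
8. S. Dughmi, T. Roughgarden, Q. Yan. From convex optimization to randomized mechanisms: toward optimal combinatorial auctions. STOC 2011.
9. H. Esfandiari, M. Hajiaghayi. Prophet secretary for matroids and XOS valuations: a separation at $1-1/e$ and a 0.6767 guarantee for i.i.d. weights. arXiv:2611.06891.
10. T. Hill, R. Kertz. Comparisons of stop rule and supremum expectations of i.i.d. random variables. *Annals of Probability*, 1982.
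11. E. Husić, Z. K. Koh, G. Loho, L. Végh. On the correlation gap of matroids. arXiv:2209.09896.
12. R. Kertz. Stop rule and supremum expectations of i.i.d. random variables: a complete comparison by conjugate duality. *Journal of Multivariate Analysis*, 1986.
13. C. MacRury, P. Nuti, J. Vondrák. Prophet inequalities and online contention resolution for matchoids. arXiv:2609.20939.
14. R. Myerson. Optimal auction design. *Mathematics of Operations Research*, 1981.
15. B. Peng, Z. G. Tang. Order-selection prophet inequality (almost) goes i.i.d. arXiv:2610.34892.
16. Q. Yan. Mechanism design via correlation gap. SODA 2011. arXiv:1008.1843.
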